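# Finiteness of motivic attractors and CM points in the hypergeometric Calabi–Yau families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider any of the fourteen hypergeometric families of Calabi–Yau threefolds, such as the mirror quintic or the mirror bicubic. For an explicit prime $p$, we prove that all but finitely many fibres over $\overline{\mathbb Q}$ have $p$-adic Galois image open in $\mathrm{GSp}_4$. No bound is placed on the degree of the parameter. Hence each family has only finitely many motivic rank-two attractors and motivic CM points, and the Hodge conjecture implies the Zilber–Pink conjecture for these families.

## 1. Introduction

A Calabi–Yau threefold is a *rank-two attractor* if $H^{3,0}\oplus H^{0,3}$ is defined over $\mathbb Q$. Moore [Mo] expected such fibres to be sparse in a one-parameter family with full monodromy. Gukov and Vafa [GV] expected the same of CM fibres. The Zilber–Pink conjecture for variations of Hodge structure [Kl, BKU] predicts that both sets are finite.

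### Previous results

- **Examples.** Candidates were found in [COES] and [BKSZ] by looking for persistent factorisations of Frobenius polynomials. Chen and Scheidegger [CS] proved that one fibre of the mirror bicubic is a modular attractor with a motivic splitting. See also [Du, XW].
- **Positive dimension.** Baldi, Klingler and Ullmo [BKU] control atypical Hodge loci of positive period dimension. Their theorem does not apply to isolated points.
- **Bounded degree.** By Cadoret and Tamagawa [CT], only finitely many fibres of *bounded degree* over $\mathbb Q$ have non-open Galois image.
- **Heights.** Urbanik [Ur] bounds the height of a motivic CM point in terms of its degree, given a suitable degeneration. As he explains, passing from this to finiteness needs an analogue of the Masser–Wüstholz isogeny estimates, which is not known outside the Shimura setting.
- **Generic points.** Baldi, Binyamini and Urbanik [BBU] prove that Hodge generic algebraic points are dense.

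To my knowledge, finiteness over $\overline{\mathbb Q}$ was not known for any family with Hodge numbers $(1,1,1,1)$ and monodromy $\mathrm{Sp}_4$, even assuming the Hodge conjecture.

### New results

The fourteen families live over $S=\mathbb P^1\setminus\{0,1,\infty\}$. Their Picard–Fuchs operators are
$$L=\theta^4-z\prod_{i=1}^4(\theta+\mu_i),\qquad \theta=z\frac{d}{dz},\qquad \mu_3=1-\mu_2,\quad \mu_4=1-\mu_1,$$
with $(\mu_1,\mu_2)$ as in the table in §7. Let $V$ be the rank-four local system and $V_p$ its $p$-adic realisation. Call $s\in S(\overline{\mathbb Q})$ **exceptional** if the image of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q(s))$ in $\mathrm{GSp}(V_{p,s})$ is not open.

**Theorem A.** *Each of the fourteen families has only finitely many exceptional points in $S(\overline{\mathbb Q})$. Here $p$ is the prime given in the table; it is $11$ for the mirror quintic and $7$ for the mirror bicubic.*

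**Corollary.** *In each of the fourteen families the following hold.*

1. *Only finitely many $s\in S(\mathbb C)$ carry an absolute Hodge tensor that is not $\mathrm{Sp}_4$-invariant. In particular, there are only finitely many rank-two attractors and CM points whose extra endomorphisms are algebraic, motivated or absolute Hodge.*
2. *If the Hodge conjecture holds, the whole Hodge locus of $V$ is finite.*
3. *Only finitely many $s\in S(\overline{\mathbb Q})$ have a persistent factorisation, that is, a Frobenius polynomial that is reducible over $\mathbb Q$ at almost all primes of $\mathbb Q(s)$.*

*Proof.* An absolute Hodge tensor is fixed by an open subgroup of the Galois group of $\mathbb Q(s)$ [De, 2.9]. If $s$ is transcendental, that subgroup contains a finite-index subgroup of the geometric monodromy, so the tensor is $\mathrm{Sp}_4$-invariant. Thus the points in (1) are algebraic and exceptional. This gives (1) and (2).

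An open subgroup of $\mathrm{GSp}_4(\mathbb Q_p)$ contains a nonempty open set of elements with irreducible characteristic polynomial. So (3) follows from Chebotarev's theorem. ∎

The attractor of [CS] is $z=-1/8$, and it belongs to the finite set in (1). Theorem A comes from a general result, whose terms are defined in §2.

**Theorem B.** *Let $V$ be a mirror family and $p$ a good prime. All but finitely many exceptional points have a conjugate in $S(\overline{\mathbb Q}_p)$ that has degree at most $3$ over $\mathbb Q_p$ and lies in a residue disc of infinite height. In particular, if every residue disc has finite height, the exceptional set is finite.*

The proof is not effective. It also does not show that Hodge classes are absolute Hodge, so statement (2) remains conditional.

### Method

The proof uses one prime and needs no heights or isogeny estimates. An exceptional point gives a Frobenius-stable horizontal line that meets the Hodge filtration atypically. The *same* line does so at every Galois conjugate of the point. Four conjugates then impose more conditions than Ax–Schanuel allows. The main work is to find four conjugates that lie in one fixed affinoid.

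The use of $p$-adic period maps together with Frobenius centralisers and Ax–Schanuel comes from Lawrence and Venkatesh [LV]. The separation into unramified and ramified points follows Buium [Bu] and Coleman [Co]; see also [DP]. Self-products of the base are used for a different purpose in [BBU], and Fu [Fu] relates attractors to Frobenius fixed points. The operator in §7.2 follows Dwork [Dw].

## 2. Mirror families and good primes

Let $S=\mathbb P^1_{\mathbb Q}\setminus\Sigma$ with $0,\infty\in\Sigma$. Let $V$ be a polarised variation of weight $3$ that occurs in the third cohomology of a family of threefolds over $S$. We assume that its étale realisations, its de Rham realisation $(\mathcal V,\nabla,F)$ and its polarisation are defined over $\mathbb Q$. We call $V$ a **mirror family** if the following hold.

- **(M1)** The Hodge numbers are $(1,1,1,1)$, and the monodromy is Zariski dense in $\mathrm{Sp}_4$.
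- **(M2)** The monodromy at $0$ is a single unipotent Jordan block. No power of the monodromy at another point has this form.
- **(M3)** Normalise the periods of $F^3$ at $0$ by $\varpi_i/\varpi_0=(\log z)^i/i!+o(1)$, and put $\log q=\varpi_1/\varpi_0$. Then the Yukawa coupling $Y=d^2(\varpi_2/\varpi_0)/d(\log q)^2=1+yq+\cdots$ has $y\ne0$.

A prime $p$ is **good** if $\Sigma$ extends to an étale divisor of $\mathbb P^1_{\mathbb Z_p}$ and, over a finite unramified extension of $\mathbb Z_p$, there exist:

- a Galois cover $\mathcal C\to\mathbb P^1$, étale outside $\Sigma$ and tame along $\Sigma$;
- a proper log smooth morphism $\mathcal X\to\mathcal C$ with reduced fibres, compactifying a family in whose third cohomology the pullback of $V$ occurs.

All large primes are good, by semistable reduction and spreading out.

Fix a good $p$. Normalise $v(p)=1$ and $\log p=0$. Let $K_0=\mathbb Q_p^{\rm nr}$, with Frobenius $\sigma$.

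Give each residue disc of $\mathbb P^1(\overline{\mathbb Q}_p)$ a centre $a$: its point of $\Sigma$ if it has one, and otherwise its Teichmüller point. Put $t=z-a$, or $t=1/z$ if $a=\infty$. Put $u=t$ if $a\notin\Sigma$. If $a\in\Sigma$, put $u=t^{1/n}$, where $n$ is the least common multiple of the ramification indices of $\mathcal C$. For each point $s$, fix a value $u(s)$ and set
$$r(s)=v(u(s))>0.$$
Let $S_\epsilon$ be the affinoid obtained by removing the discs $v(t)>\epsilon$ around $\Sigma$. We use the standard comparison theorems in the following form.

**(C1)** For every $\rho>0$ there is $\epsilon>0$ such that parallel transport is analytic on $\{(z,z'):z\in S_\epsilon,\ v(z'-z)\ge\rho\}$. On some $S_\epsilon$ with $\epsilon>0$ there is a horizontal similitude $\Phi(z):\mathcal V_{z^p}\to\mathcal V_z$.

**(C2)** Let $\mathrm{Sol}_a$ be the space of horizontal sections on $0<|u|<1$ that are defined over $K_0$ and are polynomial in $\log u$, with coefficients meromorphic at $u=0$. It has dimension $4$. It carries the operators $\varphi\alpha(z)=\Phi(z)\alpha^\sigma(z^p)$ and $N=\partial/\partial\log u$. For every $s\in S(\overline{\mathbb Q}_p)$ in the disc, evaluation at $u(s)$ identifies $\mathrm{Sol}_a$ with $D_{\rm pst}(V_{p,s})\subset\mathcal V_s\otimes\overline{\mathbb Q}_p$. This respects $\varphi$, and respects $N$ up to a nonzero scalar.

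We recall where these statements come from. The morphism $\mathcal X\to\mathcal C$ is of Cartier type [Ts2]. Its log crystalline cohomology is a log $F$-isocrystal with nilpotent residues whose connection is the Gauss–Manin connection [HK]. It is overconvergent away from the cusps [Ke1, §6].

The residue discs of $\mathcal C$ are covered by the $u$-discs. On each one, Dwork's trick gives a unique Frobenius-equivariant trivialisation. Its specialisation at $s$ is, by construction, the Hyodo–Kato isomorphism of the fibre [HK, §§4–5]. The semistable comparison theorem identifies Hyodo–Kato cohomology with $D_{\rm st}$; see [Ts1], and [Be, §3], [NN, §3] for open varieties. Thus $\Phi$ is determined fibre by fibre by the Galois representations. It therefore preserves $\mathcal V$, scales the polarisation, and descends to $S$.

The **slopes** of a residue disc are those of $\mathrm{Sol}_a$. They are symmetric about $3/2$, and the Newton polygon lies on or above the Hodge polygon. The disc has **finite height** if some slope is less than $1$. Its slopes are then
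$$(0,1,2,3),\qquad(0,\tfrac32,\tfrac32,3)\qquad\text{or}\qquad(\tfrac12,\tfrac12,\tfrac52,\tfrac52).\tag{1}$$

## 3. From Galois images to lines

Let $\mathrm{Fl}$ be the four-dimensional flag variety of $\mathrm{Sp}_4$. We use four irreducible representations $M$, each with its weight $w$ and a variety $\Omega$ of lines in $M$.

| type | $M$ | $w$ | $\Omega$ | $\dim\Omega$ | $c$ |
|---|---|---|---|---|---|
| 1 | $V$ | 3 | all lines | 3 | 2 |
| 2 | $\wedge^2_0V$ (rank 5) | 6 | all lines | 4 | 2 |
| 3 | $\mathrm{Sym}^2V\simeq\mathfrak{sp}_4$ | 6 | centres of Siegel Levi subalgebras $\mathfrak{gl}_2$ | 6 | 3 |
| 4 | $\mathrm{Sym}^4V$ | 12 | invariant lines of principal $\mathrm{SL}_2$'s | 7 | 3 |

In type 4 the line is spanned by the discriminant of a binary cubic, and its stabiliser is $\mathbb G_m\cdot\mathrm{SL}_2$.

Write $F^+M=F^{\lceil w/2\rceil}M$. In types 1–3, call a flag $F$ **incident** to $\ell\in\Omega$ if $\ell\subset F^+M$. In type 4, call it incident if it is fixed by a Borel subgroup of the corresponding $\mathrm{SL}_2$.

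The flags incident to a given line have codimension $c$ in $\mathrm{Fl}$. This is clear in type 1. In type 2, the two orbits in $\Omega$ have dimensions $4$ and $3$, and they meet $\mathbb P(F^+M)$ in dimensions $2$ and $1$. In types 3 and 4, the incident flags form finitely many projective lines.

For $\Omega'\subset\Omega$ closed, let $Z_m(\Omega')\subset\mathrm{Fl}^m$ be the Zariski closure of the set of $m$-tuples incident to a common line of $\Omega'$. Its codimension is at least $cm-\dim\Omega'$. Hence
$$\operatorname{codim}Z_m(\Omega')\ge m\quad\text{whenever}\quad\dim\Omega'\le(c-1)m.\tag{2}$$
For $m=4$ this always holds.

Call $s\in S(\overline{\mathbb Q}_p)$ **special** if, for one of the four types, the Galois group of $\mathbb Q_p(s)$ stabilises a $\mathbb Q_p$-line $\ell\in\Omega$ in $M(V_{p,s})$ whose Hodge degree is at least $w/2$.

By (C2), $D_{\rm pst}(\ell)$ is then spanned by a horizontal section $\alpha\in M(\mathrm{Sol}_a)$ with
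$$N\alpha=0,\qquad\varphi\alpha=\lambda\alpha\quad(0\le v(\lambda)\le12),\qquad\alpha(s)\in F^+.\tag{3}$$
The line through $\alpha(s)$ is incident to the Hodge flag at $s$. In type 4 this holds because the Hodge filtration is split by a cocharacter of the Tannakian group of the Galois representation [Sa, IV.2.4].

**Lemma 3.1.** *Every exceptional point has a conjugate in $S(\overline{\mathbb Q}_p)$ that is special.*

*Proof.* Let $G$ be the Zariski closure of the Galois image. If $G\supset\mathrm{Sp}_4$, the Lie algebra of the image contains $\mathfrak{sp}_4$. Since the multiplier has infinite image, the Galois image is then open. So $G\not\supset\mathrm{Sp}_4$.

Suppose $G$ has unipotent radical $R\ne1$. Then $I=V^R\cap(V^R)^\perp$ is nonzero, isotropic and $G$-stable. Thus $\det I$ is a stable line of type 1 or 2, and it is a de Rham character, pure of weight $w$. The determinant of its induction to $\mathbb Q$ is a power of the cyclotomic character times a finite character. By purity, the Hodge degrees of $\det I$ at the embeddings $\mathbb Q(s)\to\overline{\mathbb Q}_p$ have average $w/2$. One of them is therefore at least $w/2$.

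Suppose instead that $G^0$ is reductive, and put $H=(\mathbb G_mG\cap\mathrm{Sp}_4)^0\neq\mathrm{Sp}_4$. The Hodge–Tate decomposition gives $H$ a cocharacter with weights $(3,1,-1,-3)$. So, over $\overline{\mathbb Q}_p$, the group $H$ is one of the following:

- the image of that cocharacter, a maximal torus, $\mathrm{SL}_2\times\mathbb G_m$ or $\mathrm{SL}_2\times\mathrm{SL}_2$;
- a Siegel Levi subgroup $\mathrm{GL}_2$;
- a principal $\mathrm{SL}_2$.

In these three cases $M^H$ is a line of type 2, 3 and 4 respectively. It is defined over $\mathbb Q_p$ and stable under $G$. The group $G^0$ acts on it by a power of the multiplier, so its Hodge degree is $w/2$. ∎

## 4. An application of Ax–Schanuel

**Lemma 4.1.** *Let $X\subset S^m_{\mathbb C}$ be an irreducible subvariety on which the coordinates $z_i$ are nonconstant and pairwise distinct functions. Then the monodromy of $\bigoplus z_i^*V$ on $X$ is Zariski dense in $\mathrm{Sp}_4^m$.*

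*Proof.* By the Goursat–Ribet lemma, it suffices to treat a curve $X$ in $S^2$. All automorphisms of $\mathfrak{sp}_4$ are inner. So if the monodromy is not dense, then $z_1^*V\simeq z_2^*V$ on a finite cover of $X$. This isomorphism spans a rank-one Hodge structure of weight zero, so it preserves $F$.

Take a point of the completed cover at which $z_1=0$. By (M2), also $z_2=0$ there. The spaces
$$\langle1,\varpi_1/\varpi_0\rangle\subset\langle1,\varpi_1/\varpi_0,\varpi_2/\varpi_0\rangle$$
are determined by $F^3$ and the local monodromy. Hence $q_2=bq_1^e$ with $b\ne0$ and $e>0$, and $Y(q_2)$ is a constant multiple of $Y(q_1)$. Constant terms show that the multiple is $1$. Then (M3) gives $b=e=1$. So $z_1=z_2$, a contradiction. ∎

A *local period map* is the Hodge flag expressed in a local horizontal symplectic frame.

**Proposition 4.2.** *Let $\mathcal Z$ be an affinoid over a finite extension of $\mathbb Q_p$, with analytic maps $z_1,\dots,z_m:\mathcal Z\to\mathbb P^1$. Assume that near each point over $S^m$ we have*
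$$(\pi_1(z_1),\dots,\pi_m(z_m))\in Z$$
*for some local period maps $\pi_i$ and some closed $Z\subset\mathrm{Fl}^m$ of codimension at least $m$. Then only finitely many $s\in S(\overline{\mathbb Q}_p)$ have $m$ distinct Galois conjugates that are the coordinates of a point of $\mathcal Z$.*

*Proof.* Otherwise one irreducible component of $\mathcal Z$ contains such points for infinitely many $s$. On that component the $z_i$ are nonconstant and pairwise distinct. Choose a smooth point of the reduced component at which they take distinct values in $S$. Choose a formal arc through it on which every $z_i$ is nonconstant.

The Taylor series of a period map depends only on $(\mathcal V,\nabla,F)$ and the frame. An isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$ therefore gives a formal arc in $\pi^{-1}(Z)$, where $\pi$ is a complex local period map of $S^m$. By Artin approximation [Ar], $\pi^{-1}(Z)$ contains a convergent arc through the same point with all coordinates nonconstant.

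Apply the theorem of Bakker and Tsimerman [BT, Theorem 1.1] to $S^m\times Z$. Since $\operatorname{codim}Z\ge m$, it says that every positive-dimensional component of $\pi^{-1}(Z)$ lies in a proper weak Mumford–Tate subvariety of $S^m$. On such a subvariety the monodromy is not dense in $\mathrm{Sp}_4^m$. This contradicts Lemma 4.1 for the Zariski closure of the arc. ∎

## 5. Highly ramified special points have close conjugates

Fix a type, and a basis of $\mathcal M=M(\mathcal V)$ over $S$. Let $T(x)=\sum_iA_i(z)x^i$ be parallel transport from $z$ to $z+x$. Let $\mathcal E$ be the completion of $\mathbb Q_p(z)$ for the Gauss norm. Call $\beta\in\mathcal M\otimes\mathcal E$ **bounded** if $T(x)\beta$ has bounded coefficients.

We use two classical facts [Ke2, Chapters 14, 17, 18]. An $F$-isocrystal over $\mathcal E$ has a horizontal slope filtration, with the least slope at the bottom. If it has only one slope, then $T$ and $T^{-1}$ have bounded coefficients.

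**Lemma 5.1.**

(a) *The slope filtration $U$ of $\mathcal V\otimes\mathcal E$ is a full flag.*

(b) *In types 1 and 2, every bounded vector lies in the line of least slope. This remains true over any complete valued extension of $\mathcal E$.*

(c) *In all four types, $F^+\mathcal M\otimes\mathcal E$ contains no nonzero bounded vector.*

*Proof.* First take $M=V$, with a basis of the canonical extension over $S\cup\{0\}$. Let $N_0$ be the residue at $0$. The matrix $z^iA_i$ has no pole in $|z|<1$, and its value at $0$ is the coefficient of $x^i$ in $\exp(-N_0\log(1+x))$. We have $N_0^3\ne0$, and the coefficients of $\log^3(1+x)$ are not $O(i^2)$ in $p$-adic absolute value. By the maximum principle,
$$|A_i|\ \text{ is not }\ O(i^2).\tag{4}$$

In a basis adapted to $U$, write $T=DR$, where $D$ is the block diagonal part. Then $D^{\pm1}$ are bounded, and $R'=bR$ with $b$ bounded and strictly block upper triangular. So
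$$R=1+\int b+\int b\int b+\int b\int b\int b.$$
A $k$-fold iterated integral of bounded series has coefficients $O(i^k)$. If $U$ had fewer than four steps, the last term would vanish, contradicting (4). This proves (a).

Each superdiagonal entry $\eta_k$ of $R$ is unbounded. Otherwise $(1-\eta_kE_{k,k+1})R$ would satisfy an equation of the same form with $b_{k,k+1}=0$, and the triple integral would again vanish.

Take the adapted basis to be symplectic, and give its vectors degrees $0,1,2,3$. This grades every $M$. Choose an $\mathcal E$-linear functional $\psi$ on $\mathcal E[[x]]$ that kills all bounded series but no $\eta_k$. Then
$$e=\sum_k\psi(\eta_k)E_{k,k+1}$$
is a regular nilpotent element of $\mathfrak{sp}_4$, of degree $-1$.

Let $\beta\ne0$ be bounded, with top graded component $\beta_j$. Applying $\psi$ to the degree $j-1$ component of $R\beta$ gives
$$e\beta_j=0.\tag{5}$$
In types 1 and 2, $M$ is irreducible under the principal $\mathfrak{sl}_2$, so $j$ is the least degree. The same argument works over an extension field. This proves (b).

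For (c), note that $\mathcal M$ is irreducible by (M1). A proper algebraic subbundle therefore contains no nonzero horizontal subspace, even over $\mathcal E$. Indeed, the largest such subspace is obtained by repeatedly taking kernels of second fundamental forms, so it is defined over $\mathbb Q(z)$.

Apply this to the lines of least slope in $\mathcal V$ and $\wedge^2_0\mathcal V$. It shows that $U$ is opposite to $F$. So we may assume that our grading also splits $F$. By Griffiths transversality, $\nabla_{d/dz}=\nabla_0+\kappa$, where $\nabla_0$ preserves degrees and $\kappa\in\mathfrak{sp}_4$ has degree $-1$.

Suppose $\beta\in F^+$ is bounded and nonzero. By (5) and $\mathfrak{sl}_2$-theory, $\beta$ is homogeneous of degree $w/2$ and is invariant under the principal $\mathfrak{sl}_2$. This can happen only in type 4, where the invariants form a line.

Bounded vectors are stable under $\nabla$, because $T\nabla_{d/dz}\beta=(\partial_z-\partial_x)(T\beta)$. So (5) gives $\nabla_0\beta\in\mathcal E\beta$. Then $\kappa\beta$ is bounded, and (5) gives $[e,\kappa]\beta=e\kappa\beta=0$.

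The annihilator of $\beta$ is the principal $\mathfrak{sl}_2$, which has no nonzero element of degree $-2$. Hence $[e,\kappa]=0$, so $\kappa\in\mathcal Ee$ and $\kappa\beta=0$. Thus $\mathcal E\beta$ is a horizontal line inside $F^+$, a contradiction. ∎

Write $\Delta(s,\rho)=\{z:v(z-s)\ge\rho\}$. When $r(s)$ is small compared with $\rho$, this disc lifts isomorphically to a disc around $u(s)$ inside the circle $v(u)=r(s)$. We identify it with that lift.

**Proposition 5.2.** *There is $\rho>0$ with the following property. For every special point $s$ with $r(s)$ sufficiently small, $\Delta(s,\rho)$ contains at least four conjugates of $u(s)$ over $K_0$.*

*Proof.* Let $\alpha$ be as in (3), and put $r=r(s)$. Fix $k$, independent of $s$, such that $u^k\alpha$ is holomorphic at $u=0$. Write $\|\cdot\|_r$ for the supremum norm on $v(u)\ge r$.

For small $r$, the map $z\mapsto z^p$ sends the circle $v(u)=r/p$ to the circle $v(u)=r$ in the conjugate disc. The matrix $\Phi$ is bounded on $S_\epsilon$. So $\varphi\alpha=\lambda\alpha$ gives
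$$\|u^k\alpha\|_{r/p}\le p^{C_1}\|u^k\alpha\|_r.\tag{6}$$
The connection matrix is also bounded on $S_\epsilon$, so
$$\sup_{\Delta(s,C_2)}|\alpha|=|\alpha(s)|.\tag{7}$$
Here $C_1,C_2\ge1$ do not depend on $s$ or on its residue disc.

Fix an integer $B>6C_1C_2$. Consider the decreasing sequence of lattices
$$\Lambda_j=\{\beta\in F^+\mathcal M\otimes\mathcal E:\ |A_i\beta|\le1\text{ for }0\le i\le j\}.$$
By Lemma 5.1(c) their intersection is zero. Since $\mathcal O_{\mathcal E}$ is a complete discrete valuation ring, Chevalley's lemma gives $j\ge1$ with $\Lambda_j\subset p^{B+2}\Lambda_0$. So the map $\beta\mapsto(A_i\beta)_{i\le j}$ on $F^+$ has a left inverse over $\mathbb Q_p(z)$ of Gauss norm at most $p^{-B-2}$.

As $r(s)\to0$, the absolute value at $s$ of a fixed rational function tends to its Gauss norm, uniformly in the residue disc. This is seen by factoring it into linear terms. Thus $\max_{i\le j}|A_i(s)\alpha(s)|\ge p^{B+1}|\alpha(s)|$ for small $r$. With $\rho=1/j$ we obtain
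$$\sup_{\Delta(s,\rho)}|\alpha|\ge p^B|\alpha(s)|.\tag{8}$$

Choose a function $g$ that has the same supremum norm as $u^k\alpha$ both on $v(u)\ge r$ and on $\Delta(s,\rho)$. One coordinate of $u^k\alpha$, or the sum of two, will do. Now count the zeros of $g$ by Newton polygons.

- By (6), it has at most $C_1/(r-r/p)\le2C_1/r$ zeros in $v(u)\ge r$.
- By (7) and (8), it has at least $B/C_2$ zeros in $\Delta(s,\rho)$. The same holds in every conjugate disc, since $g$ is defined over $K_0$.

The element $u(s)$ has valuation $r$, so it has at least $1/r$ conjugates over $K_0$. If $\Delta(s,\rho)$ contained at most three of them, it would have at least $1/(3r)$ disjoint conjugate discs. That would give $B/(3C_2r)\le2C_1/r$, contrary to the choice of $B$. ∎

## 6. Proof of Theorem B

By Lemma 3.1, it suffices to prove the following local statement.

**Theorem 6.1.** *All but finitely many special points have degree at most $3$ over $\mathbb Q_p$ and lie in residue discs of infinite height.*

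*Proof.* Suppose there is an infinite sequence of distinct special points $s$ of one type, each of degree at least $4$ or in a disc of finite height. After passing to a subsequence, we are in one of three cases. Each will contradict Proposition 4.2.

**Case 1: $r(s)\to0$.** Take $\rho$ from Proposition 5.2 and $\epsilon$ from (C1). On the affinoid
$$\{(z_1,\dots,z_4):\ z_1\in S_\epsilon,\ v(z_i-z_1)\ge\rho\},$$
parallel transport carries the four Hodge flags into $\mathcal V_{z_1}$. Let $\mathcal Z$ be the locus where they lie in $Z_4(\Omega)$. It is closed analytic because $Z_4(\Omega)$ is closed and $\mathrm{GSp}_4$-stable.

The four close conjugates of $s$ give a point of $\mathcal Z$, since each of their Hodge flags is incident to the horizontal line through $\alpha$. By (2), this contradicts Proposition 4.2.

**Case 2: $r(s)\ge r_0>0$, and the points lie in distinct residue discs.** After discarding finitely many, the discs avoid $\Sigma$ and the residues have degree at least $4$ over $\mathbb F_p$. Extend $\sigma$ to $\overline{\mathbb Q}_p$. The points $s,\sigma s,\sigma^2s,\sigma^3s$ are distinct. Since the centres are Teichmüller points, they give a point of the affinoid
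$$\{(z_0,\dots,z_3):\ z_0\in S_0,\ v(z_i-z_0^{p^i})\ge r_0\}.$$

On this affinoid, transport from $z_i$ to $z_0^{p^i}$ and then apply $\Phi$ repeatedly. This gives a horizontal similitude $\mathcal V_{z_i}\to\mathcal V_{z_0}$. It sends $\sigma^i(\alpha(s))=\alpha^{\sigma^i}(\sigma^is)$ to $(\varphi^i\alpha)(s)$, which is a multiple of $\alpha(s)$. So the four flags are again incident to one line, and we conclude as in Case 1.

**Case 3: $r(s)\ge r_0>0$, and the points lie in one disc, with centre $a$.** Put $m=\min(4,[\mathbb Q_p(s):\mathbb Q_p])$. Frobenius permutes the inertia orbits of conjugates of $s$ cyclically. We can therefore choose distinct conjugates $\tau_1s,\dots,\tau_ms$ with $\tau_i|_{K_0}=\sigma^{n_i}$ and $0\le n_i\le3$. We may assume that $m$ and the $n_i$ are constant along the sequence.

The linearisation of $\varphi^{n_i}$ identifies $\mathrm{Sol}_{\sigma^{n_i}a}$ with $\mathrm{Sol}_a$. It rescales $N$ and sends $\alpha^{\sigma^{n_i}}$ to a multiple of $\alpha$. In this way the Hodge flag on the disc around $\sigma^{n_i}a$ gives a period map $\pi_i$ with values in the flags of $\mathrm{Sol}_a$.

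Setting $\log u=0$ gives a map $\pi_i^\flat$. It differs from $\pi_i$ by the exponential of a multiple of $N$. Since $\mathrm{Fl}$ is projective, it extends analytically over $u=0$.

If $m=4$, let $\Omega'\subset\Omega$ be the set of lines killed by $N$.

If $m\le3$, let $f$ be the residue degree of $\mathbb Q_p(s)$. Choose $\tau$ fixing $s$ with $\tau|_{K_0}=\sigma^f$, and put $\gamma=\varphi^f\tau^{-1}$, acting on $D_{\rm pst}(V_{p,s})=\mathrm{Sol}_a$. This is a linear similitude that preserves the line through $\alpha$. It depends only on $f$ and on the root of unity by which $\tau$ multiplies $u(s)$, so we may assume it is constant. Let $\Omega'$ be the set of lines in $\Omega$ killed by $N$ and fixed by $\gamma$.

In either case, let $\mathcal Z$ be the locus in the polydisc $\{v(u_i)\ge r_0\}$ where $(\pi_i^\flat(u_i))_i\in Z_m(\Omega')$. It contains the points $(\tau_iu(s))_i$. The variety $Z_m(\Omega')$ is stable under $\exp(\mathbb G_aN)$ in each factor separately. So the maps $\pi_i$ satisfy the same relation over $S^m$. By (2) and Proposition 4.2, it remains to show that
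$$\dim\Omega'\le(c-1)m.$$

This holds for $m=4$. For $m\le3$ the disc has finite height. The characteristic polynomial of $\gamma$ lies in $\mathbb Q_p[X]$, because $\gamma$ commutes with $\varphi$. The valuations of its roots are $f$ times one of the lists (1).

*Types 1–3.* Counting slopes shows that the eigenspaces of $\gamma$ in $M$ have dimension at most $2,3,4$ respectively. So $\dim\Omega'\le1,2,3$. This suffices except in types 2 and 3 with $m=1$.

In that case $f=1$. Two roots of the same half-integral valuation are then conjugate quadratic irrationals, so $\gamma$ has four distinct eigenvalues. A slope space of the maximal dimension $3$ or $4$ contains the eigenvalues $\nu$ and $\nu\xi/\xi'$, where $\nu$ is the multiplier and $\xi\ne\xi'$ are roots of equal valuation. So it is not an eigenspace. Thus $\dim\Omega'\le1$ in type 2 and $\dim\Omega'\le2$ in type 3, as required.

*Type 4.* If $\gamma$ fixes a line of $\Omega$, its eigenvalues form a geometric progression. The slopes are therefore $(0,1,2,3)$. Any principal $\mathfrak{sl}_2$ normalised by $\gamma$ then contains the element defining the slope grading. It is determined by a line in the two-dimensional degree $-1$ part of $\mathfrak{sp}_4$. Hence $\dim\Omega'\le1$. ∎

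## 7. Proof of Theorem A

### 7.1. Models

The table in §7.3 lists blocks $I_j$ of positive integers $k_i$. Let $d_j$ be the sum of the $j$th block, and put $C=\prod d_j^{d_j}/\prod k_i^{k_i}$. The standard affine model of the family is the fourfold
$$X=\Big\{(x_i):\ x_i\ne0,\ \sum_{i\in I_j}x_i=1\text{ for all }j\Big\},\qquad z=C\prod_ix_i^{k_i}.$$
For the bicubic, its fibres are the threefolds $\mathcal T^\circ_w$ of [CS], with $z=3^6w$.

Let $p\ge5$ divide no $k_i$ or $d_j$. We show that $p$ is good. The fourfold $X$ is the complement of a relative normal crossings divisor in $\prod_j\mathbb P^{|I_j|-1}_{\mathbb Z_p}$. The form $d\log z$ has unit residues $k_i$ and $-d_j$, so it has no zero on the boundary as a logarithmic form. Its only zero is $x_i=k_i/d_j$, which is a nondegenerate critical point with $z=1$.

A log blow-up makes $z$ a morphism to $\mathbb P^1$ and adds only horizontal divisors. Blow up the critical section as well. The result is proper and log smooth over $(\mathbb P^1,\{0,1,\infty\})$, with fibre multiplicities among $1,2,k_i,d_j$. Pull it back to the Fermat curve of degree $\operatorname{lcm}(2,k_i,d_j)$ and normalise. The fibres become reduced, as required.

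The holomorphic solution of $L$ is a period of the fibres of $X$ [BvS], and $L$ is irreducible with monodromy dense in $\mathrm{Sp}_4$ [BH]. So its local system $V$ occurs in their third cohomology. By the Picard–Lefschetz formula, it is the only constituent ramified at $z=1$. It is therefore defined over $\mathbb Q$ in every realisation. Its Jordan block of size four at $0$ forces weight $3$ and Hodge numbers $(1,1,1,1)$. This proves (M1).

Any other model of the family changes $V_p$ by a character, which does not change the exceptional set.

For (M3), put $A=\mu_1\mu_4$ and $B=\mu_2\mu_3$. Both lie in $(0,1/4]$. By the Frobenius method, $y$ is the coefficient of $x^2$ in $\prod(x+\mu_i)/(1+x)^4$. Thus
$$y=(1-3A)(1-3B)+AB>0.$$

Condition (M2) holds unless all $\mu_i=1/2$. In that case we pass to a quotient. The fibre is $\prod_{i=1}^4(1-y_i^2)=z$. Each sign change $y_i\mapsto-y_i$ reverses the vanishing sphere, so it acts on $V$ by $-1$. The twist of $V$ by $\sqrt{1+z}$ is therefore the unique constituent ramified at $1$ in the cohomology of
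$$\xi_1\xi_2\xi_3\xi_4=z,\qquad(1+z)\eta^2=\prod_i(1-\xi_i).$$
The involution $\xi_i\mapsto1/\xi_i$ covers $z\mapsto1/z$. So the twist descends to the line with coordinate $z/(1+z)^2$, punctured at $0,1/4,\infty$. There it satisfies (M1)–(M3). Every $p\ge5$ is good for it, as one sees by pulling the model above back to a larger tame cover. A quadratic twist changes neither slopes nor exceptional points.

In all fourteen cases it remains to find a good prime at which every residue disc of the $z$-line has finite height.

### 7.2. A test for finite height

Let $W=W(\overline{\mathbb F}_p)$.

**Lemma 7.1.** *A residue disc has finite height if $\mathcal V$ or $\wedge^2_0\mathcal V$ has a nonzero horizontal section $\alpha$ on it with coordinates in $W[[u]][1/u,1/p]$.*

*Proof.* The completion of this ring for the Gauss norm is a field containing $\mathcal E$. The series $T(x)\alpha=\alpha(z+x)$ is bounded, because the operators $\partial_z^i/i!$ preserve $W[[u]][1/u]$. By Lemma 5.1(b), $\alpha$ spans the line of least generic slope. So $\varphi\alpha=\lambda\alpha$, where $\lambda$ is a constant whose valuation is that slope.

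By Lemma 5.1(a), the generic slopes of $\mathcal V$ are four distinct integers, symmetric about $3/2$. Hence $v(\lambda)\le0$ in the first case and $v(\lambda)\le1$ in the second. Either way the disc has a slope at most $1/2$. ∎

Assume now that $p\ge5$ and that $(p-1)\mu_i\in\mathbb Z$ for all $i$. Put
$$P(x)=\prod_i(x+\mu_i),\qquad c_j(x)=\prod_{l=0}^{j-1}\frac{P(x+l)}{(x+l+1)^4},$$
and define two polynomials in $\mathbb F_p[z]$:
$$h_0=\sum_{j<p}c_j(0)z^j,\qquad h_1=\sum_{j<p}c_j'(0)z^j.$$
The degree of $h_0$ is $d=(p-1)\mu_1$.

**Proposition 7.2.** *Suppose that $h_0(1)\ne0$, and that $h_0$ is squarefree and coprime to $h_1$. Then every residue disc has finite height.*

*Proof.* Put $Q(x)=\prod_i\Gamma_p(\mu_i+px)/\Gamma_p(1+px)^4$. For $p\ge5$, the expansion of $\Gamma_p$ [Ro, Chapter VII] shows that $Q\in\mathbb Z_p\langle x\rangle$ and $Q\equiv Q_0+pQ_1x\pmod{p^2}$, with $Q_0$ a unit.

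Among the factors $\mu_i+px+l$ with $0\le l<p$, the only one divisible by $p$ is $p(\mu_i+x)$. The functional equation of $\Gamma_p$ therefore gives
$$Q(x)\,c_p(px)=c_1(x)\,Q(x+1).$$
Define an operator $\mathcal A$ by
$$\mathcal Ag(z)=\sum_{j<p}z^j\,\big(c_j(p\theta)Q(\theta)g\big)(z^p).$$
The sum defining $L\mathcal Az^x$ telescopes to $p^4\big(x^4Q(x)z^{px}-P(x)Q(x+1)z^{px+p}\big)$. As operators, therefore,
$$L\mathcal Ag=p^4\big(Q(\theta)Lg\big)(z^p).\tag{9}$$

*Finite centres with $h_0(\bar a)\ne0$.* These include $a=0$ and $a=1$. The map $g\mapsto\mathcal Ag^\sigma$ preserves $W[[z-a]]$ and reduces modulo $p$ to $g\mapsto Q_0h_0g^p$. By Hensel's lemma, $g\mapsto g-Q_0h_0g^p$ is surjective on $\overline{\mathbb F}_p[[z-a]]$ and has nonzero kernel. Successive approximation gives a nonzero fixed point $g$ over $W$. By (9), $|Lg|\le p^{-4}|Lg|$, so $Lg=0$. Lemma 7.1 applies.

*The centre $\infty$.* The same map preserves $z^{-\mu_1}W[[1/z]]$, because $c_j(-p\mu_1)=0$ for $j>d$. Modulo $p$ it sends $z^{-\mu_1}g$ to $z^{-\mu_1}Q_0(z^{-d}h_0)g^p$, and $z^{-d}h_0$ is a unit. So the same argument applies.

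*Centres with $h_0(\bar a)=0$.* Here $\bar a\ne0,1$. For a solution $g$ of $L$, put $\vec g=(g,\theta g,\theta^2g,\theta^3g)$. Use $L$ to eliminate the higher derivatives in $\mathcal Ag$. By (9), this gives a matrix $\Psi$ over $W[[z-a]]$ such that $\vec g\mapsto\Psi(z)\,\vec g(z^p)$ carries solutions to solutions.

The columns of $\Psi$ are divisible by $1,p,p^2,p^2$. Its first row begins with $B_0,B_1$, where
$$B_0\equiv Q_0h_0\pmod p,\qquad B_1\equiv p(Q_0h_1+Q_1h_0)\pmod{p^2}.$$
Modulo $p^2$, its second row begins with $\theta B_0$ and $\theta B_1+pB_0$. Thus $\Psi'=p^{-1}\wedge^2\Psi$ is integral. Modulo $p$, only its first column can be nonzero, and its top left entry is
$$Q_0^2\,(h_0^2+h_0\,\theta h_1-h_1\,\theta h_0).$$
By hypothesis, this does not vanish at $\bar a$. So the map $x\mapsto\Psi'(a)x^\sigma$ on $W^6$ has a fixed vector whose first coordinate is a unit.

The horizontal section $\alpha$ of $\wedge^2\mathcal V$ with that initial value satisfies $\alpha(z)=\Psi'(z)\alpha^\sigma(z^p)$. Since $\Psi'$ is integral and $z\mapsto z^p$ contracts residue discs, $\alpha$ is bounded.

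Finally, $\alpha$ is not a multiple of the invariant bivector, because the first coordinate of that bivector is zero. Indeed, that coordinate is a rational function and a sum of Wronskians of solutions of $L$. By the local exponents it has no finite pole and vanishes at $\infty$. So $\alpha$ has nonzero projection to $\wedge^2_0\mathcal V$, and Lemma 7.1 applies. ∎

### 7.3. The table

The last two columns are computed from the recursion $c_{j+1}(x)=c_j(x)P(x+j)/(x+j+1)^4$ in $\mathbb F_p[x]/(x^2)$. It vanishes for $j>(p-1)\mu_2$, so each row can be checked by hand.

| $(\mu_1,\mu_2)$ | blocks | $p$ | $h_0$ | $h_1/z \bmod h_0$ |
|---|---|---|---|---|
| $1/5,\ 2/5$ | (1,1,1,1,1) | 11 | $1+10z+z^2$ | $7+8z$ |
| $1/10,\ 3/10$ | (1,1,1,2,5) | 11 | $1+2z$ | $2$ |
| $1/8,\ 3/8$ | (1,1,1,1,4) | 17 | $1+14z+4z^2$ | $2+12z$ |
| $1/12,\ 5/12$ | (1,1)(1,1,4,6) | 37 | $1+31z+14z^2+33z^3$ | $8+2z+4z^2$ |
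| $1/2,\ 1/2$ | (1,1)(1,1)(1,1)(1,1) | 5 | $1+z+z^2$ | $4+3z$ |
| $1/3,\ 1/3$ | (1,1,1)(1,1,1) | 7 | $1+z+z^2$ | $5+5z$ |
| $1/4,\ 1/4$ | (1,1,2)(1,1,2) | 13 | $1+z+3z^2+10z^3$ | $11+7z+2z^2$ |
| $1/6,\ 1/6$ | (1,2,3)(1,2,3) | 7 | $1+4z$ | $1$ |
| $1/3,\ 1/2$ | (1,1)(1,1)(1,1,1) | 7 | $1+2z+5z^2$ | $6+3z$ |
| $1/4,\ 1/2$ | (1,1)(1,1,1,1) | 5 | $1+2z$ | $1$ |
| $1/6,\ 1/2$ | (1,1)(1,1,1,3) | 7 | $1+3z$ | $5$ |
| $1/4,\ 1/3$ | (1,1,1)(1,1,2) | 13 | $1+6z+9z^2+5z^3$ | $8+10z+11z^2$ |
| $1/6,\ 1/3$ | (1,1,1,1,2) | 7 | $1+5z$ | $6$ |
| $1/6,\ 1/4$ | (1,1,2)(1,2,3) | 13 | $1+7z+11z^2$ | $3+4z$ |

In every row $h_0(1)\ne0$. Euclid's algorithm shows that $h_0$ is coprime both to $h_0'$ and to the last entry. So every residue disc has finite height by Proposition 7.2, and Theorem B gives Theorem A. ∎
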